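\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}

\newcommand{\piu}{\pi_{\therefore}}
\newcommand{\Pfin}{\Pi_{\therefore,\mathrm{fin}}}
\newcommand{\Lpal}{\Lambda_{\mathrm{pal}}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\bd}{\mathbf d}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sO}{\mathsf O}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rev}{rev}

\title{On the uniform Tur\'an densities of finite families}
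\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
King, Piga, Sales, and Sch\"ulke proved that the Lagrangian of every finite palette is the uniform Tur\'an density of a finite family of $3$-graphs. These Lagrangians are algebraic. We show that finite families attain every real number in $[4/27,1]$ that can be approximated from below to within $2^{-n}$ in nondeterministic time $O(2^{n/10})$. This includes all algebraic numbers in that interval, as well as transcendental numbers such as $1/e$ and $\ln 2$. Conversely, every density of a finite family can be approximated in this way in time $2^{O(n)}$, and by a theorem of Li and Liu only palette Lagrangians occur below $4/27$. Thus the set of uniform Tur\'an densities of finite families is determined up to the constant in the exponent.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{Tur\'an density} of a family $\cF$ of $k$-graphs is the limit, as $n\to\infty$, of the largest edge density of an $n$-vertex $k$-graph containing no member of $\cF$. For nonempty families of graphs it always has the form $1-1/m$. For $k\ge3$ the set of possible values is far more complicated. It is not well-ordered by a theorem of Frankl and R\"odl~\cite{FR}, it is uncountable by a theorem of Pikhurko~\cite{Pik}, and Liu and Pikhurko~\cite{LP} showed that it contains an interval. Finite families account for only countably many values. For large $k$, Li, Liu, and Liu found transcendental numbers among them; see~\cite{LLT} for this and for related undecidability results.

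This paper concerns the uniform version of the problem, which goes back to Erd\H os and S\'os~\cite{ES} and is surveyed in~\cite{Rei}. An $n$-vertex $3$-graph is \emph{$(d,\eta)$-dense} if each vertex set $X$ spans at least $d\binom{|X|}3-\eta n^3$ edges. The \emph{uniform Tur\'an density} $\piu(\cF)$ is the supremum of those $d$ for which arbitrarily large $\cF$-free $(d,\eta)$-dense $3$-graphs exist for every $\eta>0$. We write $\Pfin$ for the set of its values on finite families. The empty family is allowed, and forbidden $3$-graphs are assumed to have an edge.

A finite \emph{palette} is a set $P\subseteq C^3$ of ordered triples over a finite set $C$. Its \emph{Lagrangian} $\Lambda_P$ is the maximum of
\[
 \lambda_P(\mathbf x)=\sum_{(a,b,c)\in P}x_ax_bx_c
\]
over all probability vectors $\mathbf x$ on $C$. Let $\Lpal$ be the set of these Lagrangians. By quantifier elimination it consists of algebraic numbers. Our starting point is the main theorem of King, Piga, Sales, and Sch\"ulke.

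\begin{theorem}[{\cite[Theorem 1.1]{KPSS}}]\label{thm:KPSS}
$\Lpal\subseteq\Pfin$.
\end{theorem}

Since then, Liu and Pikhurko~\cite{LP} have shown that $\Pfin$ is dense in an interval. Li, Liu, and Pikhurko~\cite{LLP} proved that every number sufficiently close to $1$ is the uniform Tur\'an density of a possibly infinite family, and further results on intervals were obtained by Li and Liu~\cite{LL}. These results do not say which points of an interval come from finite families. For small densities, however, Li and Liu proved a converse of Theorem~\ref{thm:KPSS}.

\begin{theorem}[{\cite[Theorem 1.2]{LL}}]\label{thm:LL}
If $\piu(\cF)<4/27$, then $\piu(\cF)\in\Lpal$.
\end{theorem}

We show that from $4/27$ onwards the only obstruction to membership in $\Pfin$ is computational.

\begin{dfn}
For $c>0$, let $\cC_c$ be the set of reals $\alpha$ for which there is a nondeterministic multitape Turing machine with the following properties. On input $n$, every branch stops within $O(2^{cn})$ steps and either rejects or outputs a finite binary fraction that is at most $\alpha$. Moreover, some branch outputs a number that is at least $\alpha-2^{-n}$.
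\end{dfn}

\begin{theorem}\label{thm:main}
We have
\[
 \Lpal\cup\Big(\big[\tfrac4{27},1\big]\cap\cC_{1/10}\Big)
 \ \subseteq\ \Pfin\ \subseteq\
 \Lpal\cup\Big(\big[\tfrac4{27},1\big]\cap\bigcup_{c>0}\cC_c\Big).
\]
\end{theorem}

The substance is the first inclusion. Every number that can be approximated to within $2^{-n}$ in time polynomial in $n$ belongs to $\cC_{1/10}$, so we obtain the following.

\begin{cor}\label{cor:main}
Every polynomial-time computable number in $[4/27,1]$ is the uniform Tur\'an density of a finite family of $3$-graphs. In particular, this holds for every algebraic number in $[4/27,1]$, and for $1/e$, $\ln 2$, and $\pi/4$.
\end{cor}

Polynomial-time computable transcendental numbers are dense in $\mathbb R$, so Theorem~\ref{thm:LL} shows that $4/27$ cannot be lowered. The corollary also shows that the inclusion in Theorem~\ref{thm:KPSS} is strict, which was one of the questions in~\cite[Section 8]{KPSS}. A related result announced by Lamaison and Wu is reported there: for some $3$-graph, no finite palette gives an optimal construction.

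Several ideas in the proof have precedents. Setting a sparse reward against a penalty for concentrating weight is the method of~\cite{FR}, and redundant digit expansions are used to fill intervals in~\cite{LLP}. Computation tableaux appear in the undecidability proof of Li and Liu~\cite{LLT}, together with the principle that an incomplete tableau should lose more than it can gain. Here the computation is infinite, and its task is to control the value of the extremal problem in which it takes place.

\section{Palettes}\label{sec:palettes}

We use the terminology of~\cite{KPSS}, but allow countable palettes. The elements of the ground set $C(P)$ are \emph{colors}, the triples of $P$ are \emph{patterns}, and $\Lambda_P$ is the supremum of $\lambda_P$ over all probability vectors. Equivalently, it is the supremum of the Lagrangians of the finite induced subpalettes $P[Z]$. A palette is \emph{non-degenerate} if no pattern repeats a color, and $\rev(P)$ is obtained by reversing all patterns. A \emph{homomorphism} $Q\to P$ is a map of colors that takes patterns to patterns. Its existence implies $\Lambda_Q\le\Lambda_P$.

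We say that $P$ \emph{paints} an ordered $3$-graph if the pairs of vertices have a coloring $\chi$ with $(\chi(uv),\chi(uw),\chi(vw))\in P$ for all edges $u<v<w$. It paints an unordered $3$-graph if it does so for some order, and it is \emph{$\cF$-deficient} if it paints no member of $\cF$. The next theorem is due to Lamaison~\cite{Lam} for single $3$-graphs. For families see~\cite[Theorem 1.4]{LSWZ} and~\cite[Theorem 2.1]{LL}.

\begin{theorem}\label{thm:palette}
For every family $\cF$, the density $\piu(\cF)$ is the supremum of $\Lambda_Q$ over all finite $\cF$-deficient palettes $Q$.
\end{theorem}

Our main technical result is therefore the following.

\begin{theorem}\label{thm:tech}
For every $\alpha\in(4/27,1)\cap\cC_{1/10}$ there are a finite family $\cF$ and a countable $\cF$-deficient palette $P$ such that $\Lambda_Q\le\alpha\le\Lambda_P$ for all finite $\cF$-deficient palettes $Q$.
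\end{theorem}

The palette $P$ has a finite part, which brings its Lagrangian close to $\alpha$, and an infinite part, which corrects the error. The finite part relies on the next lemma.

\begin{lemma}\label{lem:dense}
The Lagrangians of finite non-degenerate palettes are dense in $[0.1227,1]$.
\end{lemma}

This also follows from the result of Li and Liu, quoted in~\cite{GPRS}, that every number in $[4/9,1)$ is an ordinary Tur\'an density of $3$-graphs. We give a direct proof in Appendix~\ref{app:dense}.

Let $\cJ$ be the set of sums of three numbers, each of the form $1-1/s$ or $(1-1/s)/2$ with an integer $s\ge1$. Given $j\in\cJ$, let $J_1,J_2,J_3$ be the corresponding loopless digraphs: complete on $s$ vertices for a summand of the first form, and a transitive tournament on $s$ vertices for one of the second. To \emph{$j$-attach} a set $X$ of new colors to a palette $H$, put
\[
 W=C(H)\times V(J_1)\times V(J_2)\times V(J_3)
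\]
and take all triples in $W^3$ that project to patterns of $H$. For each $p\in[3]$, add all triples whose $p$-th entry lies in $X$ and whose other two entries lie in $W$ and project to an arc of $J_p$. If $W$ and $X$ have weights $w$ and $x$, these patterns contribute at most $\Lambda_Hw^3+jxw^2$. A product weighting of $W$ gives equality.

Throughout, $D\equiv2\pmod4$ is a sufficiently large absolute constant, and
\[
 N=D^4,\qquad T=N^3,\qquad \Delta=D^3+7,\qquad
 \cE=\Big[\frac1{3N},\frac{50}N\Big]^4.
\]
A \emph{network} $\Gamma$ is an orientation of a countable simple graph of maximum degree at most $\Delta$, with a root $r$ and a \emph{type} in $[4]$ on each arc. For $\eps\in\cE$, let $A_\eps$ be the symmetric adjacency matrix in which arcs of type $i$ have weight $\eps_i$. Its row sums are at most $100/D$. The \emph{Green function}
\[
 G_\Gamma(\eps)=\big((I-A_\eps)^{-1}\big)_{rr}\in[1,2]
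\]
is the total weight of the closed walks at the root. We call $\Gamma$ \emph{sparse} if the graph formed by each type is triangle-free, the graphs of types $2$ and $3$ have maximum degree at most $2$, and each of the other two can be reoriented so that all out-degrees are at most $1$.

\begin{dfn}\label{dfn:P}
Fix a finite non-degenerate palette $H$, a number $j\in\cJ$, and an integer $n\ge3$. For a network $\Gamma$, let $X$ be the disjoint union of the classes
\[
 X_1=\{c\},\qquad X_2=Y=V(\Gamma)\cup\{\infty\},\qquad X_3=\{l_0,\dots,l_{N-1}\}
\]
and singletons $X_4,\dots,X_n$. The palette $P(\Gamma)$ is obtained by $j$-attaching $X$ to $H$ and adding
\begin{enumerate}
\item[(a)] all triples in $X_i\times X_{i'}\times W$ with $i<i'$;
\item[(b)] $(u,v,c)$ for all distinct $u,v$ that both lie in $X_2$ or both lie in $X_3$;
\item[(c)] $(u,v,l_i)$ for every arc $uv$ of $\Gamma$ of type $i$;
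\item[(d)] $(\infty,\infty,c)$ and $(r,l_0,c)$.
\end{enumerate}
\end{dfn}

Put $Y^\circ=Y\setminus\{r\}$. Three properties of $P(\Gamma)$ will be used repeatedly.
\begin{enumerate}
\item[(P1)] The only color repeated within a pattern is $\infty$.
\item[(P2)] If a pattern has exactly one entry in $Y$, and this entry lies in $Y^\circ$, then replacing it by any color of $Y^\circ$ gives another pattern.
\item[(P3)] A pattern with at least two entries in $Y$ has them in its first two positions, and its third entry is one of $c,l_1,\dots,l_4$.
\end{enumerate}

\subsection*{Organization}
In Section~\ref{sec:ramsey} we find a finite family for which the only competitors of $P(\Gamma)$ are palettes $P(\Gamma')$ with $\Gamma'$ locally contained in $\Gamma$. Section~\ref{sec:weights} expresses the Lagrangians of these palettes through Green functions. Section~\ref{sec:walks} introduces networks whose Green functions are tuned by a sequence of digits, and Section~\ref{sec:stability} shows that local conditions can enforce suitable digits. The proofs of Theorems~\ref{thm:tech} and~\ref{thm:main} are completed in Section~\ref{sec:main}.

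\section{A Ramsey argument}\label{sec:ramsey}

We need two Ramsey statements, namely Propositions 4.3 and 4.5 of~\cite{KPSS}.
\begin{enumerate}
\item[(R1)] For every finite ordered graph $\cG$ with labeled edges and every $t$, there is a finite ordered graph $\cG'$ with labeled edges such that each $t$-coloring of its edges admits an induced copy of $\cG$, preserving order and labels, on which the color of an edge depends only on its label.
\item[(R2)] For every $k\ge2$ there is a finite ordered linear $k$-graph such that, in any other order of its vertices, some edge appears in its original order or in the reverse of that order.
\end{enumerate}
For finite target palettes, the next lemma is the separation theorem of~\cite[Lemma 4.1]{KPSS} and~\cite{KKLT}. Its extension to $P(\Gamma)$ uses the bound on the degrees.

\begin{lemma}\label{lem:separate}
Let $P=P(\Gamma)$. If a finite palette $R$ has no homomorphism to $P$ or to $\rev(P)$, then some finite $3$-graph is painted by $R$ but not by $P$.
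\end{lemma}

\begin{proof}
We first construct an ordered $3$-graph with this property, using only that $R\not\to P$. For large $m$, label the pairs of $[m]$ by colors of $R$ so that every subset of size at least $(m-2)/\Delta^{|C(R)|}$ spans all labels. A random labeling works, by a union bound over the $2^m$ subsets. Call the elements of $[m]$ \emph{layers}. For each $a\in C(R)$ add a layer $a^-$ before $[m]$ and a layer $a^+$ after $[m]$, and give the label $a$ to the pairs $a^-i$ and $ia^+$ for all $i\in[m]$.

The graph $\cG$ has a first vertex $v_0$, followed by the vertices $(u,i)$, where $u\in C(R)$ and $i$ is a layer, listed layer by layer. Join $v_0$ to $(u,i)$ by an edge labeled $u$. If two layers form a pair labeled $a$, join them completely by edges labeled $a$. Take $\cG'$ from (R1) with $t=|C(P)\setminus Y^\circ|+1$. Let $F_1$ consist of the triangles $u<v<w$ of $\cG'$ for which the labels of $uv,uw,vw$ form a pattern of $R$. Then $R$ paints $F_1$.

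Suppose that $P$ paints the ordered $3$-graph $F_1$ by a coloring $\chi$. Merge all colors of $Y^\circ$ into one symbol $*$. On some copy of $\cG$, every edge labeled $u$ then has the same merged color $\psi_0(u)$. Write $\chi_i(u)$ for the value of $\chi$ on the edge from $v_0$ to $(u,i)$ in this copy.

Call $u$ \emph{pinned} if $\psi_0(u)=*$ and $u$ occurs in a pattern of $R$ whose image under $\psi_0$ lies in $\{r,*\}^2\times\{l_1,\dots,l_4\}$. If that pattern is $(u,u',a)$, then $\chi_i(u)$ is a neighbor of $\chi_{a^+}(u')$ in $\Gamma$ for every $i\in[m]$. If it is $(u',u,a)$, the same holds with $a^-$. Hence there is a set $I\subseteq[m]$ of size at least $m/\Delta^{|C(R)|}$ on which $\chi_i(u)$ is constant for each pinned $u$. Define $\psi(u)$ to be this constant if $u$ is pinned, to be $\infty$ for the other colors with $\psi_0(u)=*$, and to be $\psi_0(u)$ otherwise.

Given $(u,u',a)\in R$, choose $i<i'$ in $I$ with label $a$. The triangle $v_0,(u,i),(u',i')$ receives a pattern $p$ of $P$, which differs from $(\psi(u),\psi(u'),\psi(a))$ only by exchanging colors of $Y^\circ$. If $p$ has at most one entry in $Y$, the latter triple is a pattern by (P2). Otherwise (P3) applies. If $p$ ends in one of $l_1,\dots,l_4$, then no entry has changed. If it ends in $c$, then any changed entry has become $\infty$, which again gives a pattern. Thus $\psi$ is a homomorphism $R\to P$, a contradiction.

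Applying this to $\rev(R)$ and reversing the order gives an ordered $F_2$ that is painted by $R$ but not by $\rev(P)$. Place a copy of an ordered disjoint union of $F_1$ and $F_2$ on each edge of the hypergraph from (R2). By linearity, $R$ paints the resulting $3$-graph. If $P$ painted it in some order, then $P$ would paint $F_1$ or $\rev(P)$ would paint $F_2$.
\end{proof}

A rooted digraph $\Gamma'$ with typed arcs is \emph{$K$-locally contained} in $\Gamma$ if every subgraph with at most $K$ vertices, none of them isolated, has an injective homomorphism to $\Gamma$ that preserves types and sends a vertex to the root exactly when it is the root. For $K\ge\Delta+2$, this implies that $\Gamma'$ is a network.

\begin{prop}\label{prop:family}
For every network $\Gamma$ and $K\ge\Delta+2$ there is a finite family $\cF$ such that $P(\Gamma)$ is $\cF$-deficient and the following holds. Every finite $\cF$-deficient palette $Q$ satisfies $\Lambda_Q\le\Lambda_{P(\Gamma')}$ for some finite network $\Gamma'$ that is $K$-locally contained in $\Gamma$.
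\end{prop}

\begin{proof}
Write $P=P(\Gamma)$ and $A=C(P)\setminus Y^\circ$. Set $K_{|A|}=K$ and $K_i=K+K|A|K_{i+1}$ for $0\le i<|A|$. For each palette on at most $2K_0^2$ colors that maps neither to $P$ nor to $\rev(P)$, put a $3$-graph from Lemma~\ref{lem:separate} into $\cF$.

Let $Q$ be finite and $\cF$-deficient. We restrict $Q$ to the support of an optimal weighting with minimal support. Then any two colors lie in a common pattern. Otherwise $\lambda_Q$ would be convex along the segment that transfers weight between them, and the support could be reduced.

Either all induced subpalettes of $Q$ on at most $K_0^2$ colors map to $P$, or all map to $\rev(P)$, since the union of two counterexamples would paint a member of $\cF$. Reversing $Q$ if necessary, we assume the former. Call a homomorphism $Q[Z]\to P$ \emph{admissible} if no color other than $\infty$ has two preimages. Every $Z$ with $|Z|\le K_0$ has an admissible map: add a pattern through each pair of colors of $Z$, and use (P1).

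We next identify the colors of $A$ in $Q$ by the bounded search argument of Li, Liu, and Liu (see~\cite[Section 2]{LLT}). An injection $\sigma\colon S\to A$, with $S\subseteq C(Q)$, is \emph{robust} if it extends admissibly to $S\cup Z$ whenever $|Z|\le K_{|S|}$. The empty map is robust. Choose a robust $\sigma$ with $|S|$ maximal. We claim that
\begin{equation}\label{eq:extend}
 \text{if $|Z|\le K$, then some admissible extension to $S\cup Z$ sends $Z\setminus S$ into $Y^\circ$.}
\end{equation}
If $Z$ is a counterexample, then $|S|<|A|$. There are at most $K|A|$ injections $\sigma'$ into $A$ that extend $\sigma$ by one color of $Z$. For each of them choose a set $Z_{\sigma'}$ showing that it is not robust. The union of $Z$ and these sets has size at most $K_{|S|}$, so $\sigma$ extends admissibly to it. By the choice of $Z$, this extension contains some $\sigma'$, contrary to the choice of $Z_{\sigma'}$.

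Identify $S$ with $\sigma(S)$. Let $\Gamma'$ have vertex set $(C(Q)\setminus S)\cup\{r\}$, with an arc $uv$ of type $i$ whenever $(u,v,l_i)\in Q$. By~\eqref{eq:extend}, it is $K$-locally contained in $\Gamma$. If $(u,u,c)\in Q$, then the maps in~\eqref{eq:extend} send $u$ to $\infty$, so $u$ is isolated in $\Gamma'$ and is not the root. Now send all isolated vertices other than $r$ to $\infty$ and fix the remaining colors. By~\eqref{eq:extend}, (P2), and (P3), this is a homomorphism $Q\to P(\Gamma')$.
\end{proof}

\section{Properties of optimal weightings}\label{sec:weights}

Put $g=\Lambda_H$. In a weighting of $P(\Gamma)$, let $w$ be the weight of $W$, let $s_i$ be that of $X_i$, and put $x=1-w$. Let $\ell$ and $z$ be the vectors of weights on $X_3$ and $V(\Gamma)$, and let $e_i(z)=\sum z_uz_v$, summed over the arcs of type $i$. Norms are Euclidean unless indicated otherwise. After optimizing inside $W$, the value of the weighting is
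\begin{equation}\label{eq:value}
 gw^3+jxw^2+\frac w2\Big(x^2-\sum_{i=1}^ns_i^2\Big)+B,
\end{equation}
where the contribution of the patterns inside $X$ is
\[
 B=s_1\big(s_2^2+s_3^2-\|\ell\|^2-\|z\|^2+\ell_0z_r\big)+\sum_{i=1}^4\ell_ie_i(z).
\]
With $\eps_i=\ell_i/(2s_1)$, the terms involving $z$ add up to $s_1\big(\ell_0z_r-z^{\mathsf T}(I-A_\eps)z\big)$. For $\eps\in\cE$, their maximum is
\begin{equation}\label{eq:green}
 \tfrac14s_1\ell_0^2\,G_\Gamma(\eps),\qquad\text{attained at }z=\tfrac12\ell_0(I-A_\eps)^{-1}\mathbf 1_r.
\end{equation}
This vector is nonnegative, and its entries sum to at most $\ell_0$.

For a rational $\kappa>0$, let $\Omega$ be the compact set of nonnegative $(w,s,\ell)$ with $w+\sum s_i=1$, $\sum\ell_i=s_3$, and
\[
 \frac\kappa{2n}\le s_1,s_2,s_3\le\frac2n,\qquad s_1\le2s_2,\qquad
 \frac1{3N}\le\frac{\ell_i}{2s_1}\le\frac{50}N\quad(0\le i\le4).
\]
For continuous $G\colon\cE\to[0,2]$, let $\Phi_g(G)$ be the maximum of~\eqref{eq:value} over $\Omega$ with $B$ replaced by
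\[
 s_1\big(s_2^2+s_3^2-\|\ell\|^2\big)+\tfrac14s_1\ell_0^2\,G(\eps).
\]
This is continuous and nondecreasing in $g$. Moreover, there is $c_0>0$, depending only on $\Omega$, such that
\begin{equation}\label{eq:sensitive}
 c_0\min(G'-G)\le\Phi_g(G')-\Phi_g(G)\le\max(G'-G)\qquad\text{whenever }G'\ge G.
\end{equation}

\begin{prop}\label{prop:host}
For every $\alpha\in(4/27,1)$ there are $j,\kappa,n$ and $0.1227<g_-<g_+<1$ such that the following statements hold, where in \textup{(ii)} and \textup{(iii)} we assume $g=\Lambda_H\in[g_-,g_+]$.
\begin{enumerate}
\item[(i)] $\Phi_{g_-}(G)<\alpha<\Phi_{g_+}(G)$ for every continuous $G\colon\cE\to[0,2]$.
\item[(ii)] $\Lambda_{P(\Gamma)}\ge\Phi_g(G_\Gamma)$ for every network $\Gamma$.
\item[(iii)] $\Lambda_{P(\Gamma)}\le\max\{\alpha,\Phi_g(G_\Gamma)\}$ for every finite sparse network $\Gamma$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $j\in\cJ$ from the following table, with $s$ large in the last column.
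\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|ccccccc}
\alpha&(\frac4{27},\frac16)&[\frac16,\frac5{24})&[\frac5{24},\frac14)&[\frac14,\frac13)&[\frac13,\frac12)&[\frac12,\frac23)&[\frac23,1)\\ \hline
j&\frac12&\frac14+\frac38&\frac34&1&\frac32&2&3-\frac3s
\end{array}
\]
In each case $3\alpha<j\le6\alpha-1/3$ and $(4j+2)/27\le\alpha$. Let $p(g)$ be the maximum of $gw^3+jxw^2+wx^2/2$ over $w\in[0,1]$. It is continuous and strictly increasing. Since $w^3/8+wx/2$ and $xw^2$ are both at most $4/27$, we have $p(1/8)\le(4j+2)/27\le\alpha$. Since $j>3\alpha$, taking $x$ small shows that $p(\alpha)>\alpha$. Hence $p(g_*)=\alpha$ for some $g_*\in[1/8,\alpha)$.

Let $\Gamma$ be finite and sparse, and put $\sigma=s_1+s_2+s_3$. The Motzkin--Straus theorem~\cite{MS} gives $e_i(z)\le s_2^2/4$. Therefore
\[
 B\le s_1(s_2^2+s_3^2)+\tfrac14s_2^2s_3\le\tfrac4{27}\sigma^3.
\]
For the second inequality, the middle expression is at most $s_1(s_2+s_3)^2$ if $s_2\le8s_1$, and at most $\sigma^3/9+\sigma^3/27$ otherwise. It follows that~\eqref{eq:value} is at most
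\[
 \Psi_g(w,\sigma)=gw^3+jxw^2+\frac{wx^2}2+\sigma^2\Big(\frac{4\sigma}{27}-\frac w6\Big).
\]
We claim that $\Psi_{g_*}(w,\sigma)<\alpha$ for $0<\sigma\le x$. If $w>8x/9$, the last term is negative and the claim follows. Otherwise $\Psi_{g_*}(w,\sigma)\le\Psi_{g_*}(w,x)$, and
\begin{align*}
 \alpha-\Psi_{g_*}(w,x)
 &=(\alpha-\tfrac4{27})x^3+(3\alpha-\tfrac13)x^2w+(3\alpha-j)xw^2+(\alpha-g_*)w^3\\
 &\ge(\alpha-\tfrac4{27})x^3+(6\alpha-\tfrac13-j)xw^2>0.
\end{align*}
Thus $\Psi_{g_*}\ge\alpha$ only at points with $\sigma=0$ and $0<w<1$. By compactness, there are a rational $\kappa>0$ and a small $\zeta>0$ such that, with $g_\pm=g_*\pm\zeta$,
\begin{equation}\label{eq:local}
 g\le g_+\text{ and }\Psi_g(w,\sigma)\ge\alpha
 \quad\text{imply}\quad w,x\ge\kappa\text{ and }\sigma\le\kappa/18.
\end{equation}
Now let $n$ be sufficiently large.

We have $\Phi_{g_-}(G)\le p(g_-)+O(n^{-3})<\alpha$. Taking $w$ optimal for $p(g_*)$ and both $s$ and $\ell$ uniform gives a point of $\Omega$, whence $\Phi_{g_+}(G)\ge\alpha+\zeta\kappa^3-1/n>\alpha$. This proves (i). Part (ii) follows from~\eqref{eq:green}, since $\ell_0\le s_2$ on $\Omega$ and the unused weight of $Y$ can be placed on $\infty$.

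For (iii), take an optimal weighting and suppose that its value is at least $\alpha$. By~\eqref{eq:green}, it suffices to show that $(w,s,\ell)\in\Omega$. With the proportions inside each class fixed, $B$ is a cubic form in $s_1,s_2,s_3$ whose coefficients lie between $0$ and those of $\sigma^3$. Its partial derivatives therefore lie in $[0,3\sigma^2]$. Moving weight from $X_i$ to $X_{i'}$ cannot increase~\eqref{eq:value}, so~\eqref{eq:local} gives
\[
 |s_i-s_{i'}|\le3\sigma^2/\kappa\le\sigma/6\qquad\text{for all }i,i'.
\]
Hence $\sigma\le3/n+\sigma/2$, and then $s_i=x/n+O(n^{-2})$. In particular, $s_1,s_2,s_3$ lie in $[\kappa/(2n),2/n]$ and agree to within a factor $1.01$.

It remains to bound $\ell'=(\ell_0,\dots,\ell_4)$. Sparseness gives $e_i(z)\le s_2\|z\|$ for $i=1,4$, and $e_i(z)\le\min\{\|z\|^2,s_2^2/4\}\le s_2\|z\|/2$ for $i=2,3$. By Cauchy--Schwarz,
\[
 s_1\ell_0z_r+\sum_{i=1}^4\ell_ie_i(z)
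 \le\sqrt{s_1^2+\tfrac52s_2^2}\;\|\ell'\|\|z\|
 \le0.95\,s_1\big(\|\ell'\|^2+\|z\|^2\big).
\]
Comparison with the weighting in which $z=0$ and $\ell$ is uniform now yields
\[
 0.05\|\ell'\|^2+\frac{(s_3-\|\ell'\|_1)^2}N\le\frac{s_3^2}N,
\]
and so $\|\ell'\|\le90s_3/N$. Finally, each of $l_0,\dots,l_4$ is at least as heavy as each of $l_5,\dots,l_{N-1}$, since otherwise a small transfer of weight would increase $B$. Hence $\ell_i\ge0.9s_3/N$ for $0\le i\le4$, and $(w,s,\ell)\in\Omega$.
\end{proof}

From now on we fix $\alpha\in(4/27,1)\cap\cC_{1/10}$ and the parameters given by Proposition~\ref{prop:host}.

\section{Closed walks and digits}\label{sec:walks}

The \emph{skeleton} is the following network. For $k\ge0$ its $k$-th \emph{level} is $\mathbb Z_{D^k}\times\mathbb Z_{D^{2k}}$, and the only vertex of level $0$ is the root. A vertex $(i,t)$ of level $k\ge1$ receives an arc of type $1$ from its \emph{parent} $(\lfloor i/D\rfloor,\lfloor t/D^2\rfloor)$ in level $k-1$. Within its own level it sends an arc of type $2$ to $(i+1,t)$ and an arc of type $3$ to $(i,t+1)$. Its \emph{index} is $(i\bmod D,\,t\bmod D^2)$. We call the vertex $o_k=((D/2)^k,0)$ of level $k\ge1$ the $k$-th \emph{site}. As $D/2$ is odd, no site has index $(0,0)$.

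We shall attach a tree with arcs of type $4$ to every vertex other than the root. Let $b=O(\log D)$ be an integer with $2^b\ge T$. Its value depends only on $D$ and is fixed in Section~\ref{sec:stability}. For $0\le d\le T$, the \emph{tree with digit $d$} is the complete binary tree of depth $4b$ with its first $d$ leaves deleted.

The \emph{return weight} $q$ of a rooted tree is the total weight of the nontrivial walks from its root that return there for the first time at their last step. When counting closed walks, a pendant tree may be replaced by a loop of weight $q$. We have $q=\sum\eps_4^2/(1-q')$, where $q'$ runs over the return weights of the subtrees at the children of the root. Thus $q\le3\eps_4^2$ for binary trees. Deleting a leaf changes the return weight at its parent by $\eps_4^2$, and each further step towards the root multiplies the change by a factor between $\eps_4^2$ and $\eps_4^2(1+7\eps_4^2)$. Let $q_d$ be the return weight of the tree with digit $d$, and put $\xi=\eps_4^b$. We obtain
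\begin{equation}\label{eq:digits}
 \xi^8\le q_d-q_{d+1}\le2\xi^8\qquad\text{and}\qquad q_0-q_T\le\xi^7.
\end{equation}

Given a function $\tau$ with values in $[0,\xi^6]$, let $A^\tau$ be the matrix $A_\eps$ of the skeleton with a loop of weight $q_0-\tau(v)$ added at each $v\ne r$. Put $f^\tau=(I-A^\tau)^{-1}\mathbf 1_r$ and $G_\tau=f^\tau(r)$. The resolvent identity reads
\begin{equation}\label{eq:resolvent}
 G_\tau-G_{\tau'}=\sum_{v\ne r}\big(\tau'(v)-\tau(v)\big)f^\tau(v)f^{\tau'}(v).
\end{equation}
Let $\rho$ be the smaller solution of
\begin{equation}\label{eq:rho}
 q_0+2\eps_2+2\eps_3+\eps_1/\rho+D^3\eps_1\rho=1.
\end{equation}
Then $\eps_1\le\rho\le1.1\eps_1$, and $f^0$ equals $\rho^k/(1-D^3\eps_1\rho)$ on level $k$. The sites have been placed far apart so that changing all their digits hardly affects this vector.

\begin{lemma}\label{lem:harnack}
If $0\le\tau\le\xi^6$ is supported on the sites and one further vertex, then $(1-8\xi^6)f^0\le f^\tau\le f^0$. In particular, $0.9\rho^k\le f^\tau\le1.1\rho^k$ on level $k$.
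\end{lemma}

\begin{proof}
Since $0\le A^\tau\le A^0$ entrywise, we have $0\le f^\tau\le f^0$. Consider the random walk with transition probabilities $A^0_{uv}f^0(v)/f^0(u)$. They sum to $1$ except at the root, where the walk stops with the remaining probability. The identity $f^0-f^\tau=(I-A^0)^{-1}(\tau f^\tau)$ shows that $1-f^\tau(v)/f^0(v)$ is at most $\xi^6$ times the expected number of visits to the support of $\tau$, starting from $v$. We show that this expectation is at most $8$.

Until it stops, the walk moves to the parent with probability $\eps_1/\rho\ge0.9$, moves to a child with total probability $D^3\eps_1\rho\le D^{-2}/2$, and otherwise stays in its level. By the formulas for a biased walk on $\mathbb Z$, each level is visited at most twice in expectation, and level $k$ is reached from level $h<k$ with probability at most $D^{-2(k-h)}$.

Give the vertex $(i,t)$ of level $h$ the position $i/D^h\in\mathbb R/\mathbb Z$. A step from level $h$ changes the position by at most $D^{1-h}$. The expected distance traveled before the last visit to level $k$ is therefore at most
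\[
 \sum_{h\ge0}2D^{1-h}\min\{1,D^{-2(k-h)}\}\le4D^{1-k}.
\]
The position of $o_k$ is $2^{-k}$, which is at distance at least $2^{-k-1}$ from that of any other site. By Markov's inequality, a walk starting at another site reaches $o_k$ with probability at most $8D(2/D)^k$. These bounds sum to less than $1$ over $k\ge2$. Conditioning on the first site visited, we see that the walk meets at most three distinct sites in expectation. Hence it meets at most four vertices of the support in expectation. Once reached, each is visited at most twice in expectation.
\end{proof}

For a sequence $\bd=(d_1,d_2,\dots)$ in $\{0,\dots,T\}$, write $G_\bd=G_\tau$, where $\tau(o_k)=q_0-q_{d_k}$ and $\tau$ vanishes elsewhere. This is the Green function of the skeleton with a tree of digit $d_k$ at $o_k$ and trees of digit $0$ at all other vertices except the root. We abbreviate $\Phi_g(G_\bd)$ to $\Phi_g(\bd)$ and write $\overline d$ for an infinite string of digits $d$.

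\begin{lemma}\label{lem:expansion}
There are a finite non-degenerate palette $H$ with $g=\Lambda_H\in[g_-,g_+]$ and a sequence $\bd$ such that $\Phi_g(\bd)=\alpha$ and
\[
 \Phi_g(d_1,\dots,d_k,\overline T)\le\alpha-2D^{-9k}\qquad\text{for all sufficiently large }k.
\]
\end{lemma}

\begin{proof}
For a finite string $p$ of digits smaller than $T$, let
\[
 I(p)=\big[\Phi_g(p,\overline{T-1}),\ \Phi_g(p,\overline0)\big].
\]
By Proposition~\ref{prop:host}(i), some $g'\in(g_-,g_+)$ satisfies $\Phi_{g'}(\overline{T-1})=\alpha$. By~\eqref{eq:sensitive} and~\eqref{eq:resolvent}, we have $\Phi_{g'}(\overline0)>\alpha$. Lemma~\ref{lem:dense} thus provides $H$, with $g$ slightly smaller than $g'$, such that $\alpha\in I(\varnothing)$.

Let $p$ have length $k-1$ and let $d<T-1$. From~\eqref{eq:digits},~\eqref{eq:resolvent}, and Lemma~\ref{lem:harnack} we get
\[
 G_{(p,d+1,\overline0)}-G_{(p,d,\overline{T-1})}
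 \ge\xi^8\rho^{2k}\big(0.8(T-1)\rho^2-3\big)>0
\]
throughout $\cE$, because $\rho\ge1/(3N)$ and $T=N^3$. So consecutive intervals among $I(p,0),\dots,I(p,T-1)$ overlap, and together they cover $I(p)$. We can therefore choose $\bd$ with $\alpha\in I(d_1,\dots,d_k)$ for all $k$. These intervals contain $\Phi_g(\bd)$ and their lengths tend to zero, so $\Phi_g(\bd)=\alpha$. The same estimates give a constant $c_1>0$ with
\[
 \alpha-\Phi_g(d_1,\dots,d_k,\overline T)
 \ge\Phi_g(d_1,\dots,d_k,\overline{T-1})-\Phi_g(d_1,\dots,d_k,\overline T)
 \ge c_1(3N)^{-2k}.
\]
As $(3N)^2=9D^8<D^9$, the lemma follows.
\end{proof}

We fix $H$, $g$, and $\bd$ as in this lemma and write $\Phi=\Phi_g$. The hypothesis $\alpha\in\cC_{1/10}$ is used only in the next step.

\begin{lemma}\label{lem:verifier}
There is a nondeterministic multitape machine $M$ that runs in time $O(D^{0.9k})$ on strings $p$ of $k$ digits, accepts $p$ only if $\Phi(p,\overline T)\le\alpha$, and accepts $(d_1,\dots,d_k)$ for all sufficiently large $k$.
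\end{lemma}

\begin{proof}
It suffices to compute, in time $O(D^{k/2})$, a binary fraction $u$ with $0\le u-\Phi(p,\overline T)\le D^{-9k}$. Indeed, $M$ can then run the machine for $\alpha$ on input $\lceil9k\log_2D\rceil$ and accept if the output is at least $u$. The last assertion then follows from Lemma~\ref{lem:expansion}.

Let $\tau$ correspond to $(p,\overline T)$. Since $\|A^\tau\|\le D^{-1/2}$, truncating the series $G_\tau=\sum_m((A^\tau)^m)_{rr}$ at $m=20k$ causes an error of at most $D^{-10k}$. The matrix $A^\tau$ is a linear combination of eight operators: summing over children, copying to children, four shifts, restriction to the non-root vertices, and multiplication by $\tau$. Expand each power into words in these operators, and apply each word to $\mathbf 1_r$.

At each stage the result is supported on one level. There it is a monomial in $\eps_1,\eps_2,\eps_3,q_0$ and the differences $q_0-q_d$, multiplied by a product $\varphi_1(i)\varphi_2(t)$ of two integer step functions on cycles. Shifting and copying do not increase the number of jumps of either step function. Summing over children at most doubles it, and multiplication by $\tau$ leaves at most two jumps. Thus there are at most $2^{20k+1}$ jumps, whose locations and values have $O(k)$ bits. Storing only these data, we compute the truncated series in time $2^{Ck}k^{O(1)}$, where $C$ does not depend on $D$. For large $D$ this is $O(D^{k/2})$.

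The $q_d$ are fixed rational functions of $\eps_4$, and $g$ is a fixed algebraic number. Whether the truncated objective reaches a given binary fraction with $O(k)$ bits on $\Omega$ is therefore a sentence over the reals with a fixed number of variables and polynomials, of degree $O(k)$ and with coefficients of $O(k)$ bits. For a fixed number of variables, such sentences are decidable in time polynomial in the degree and the bit length~\cite{Col}. Bisection gives $u$.
\end{proof}

\section{Stability argument}\label{sec:stability}

We now write an accepting computation of $M$ into every sufficiently deep level of the skeleton. The information is stored in the directions of arcs, so it has no effect on the Green function.

A \emph{letter} is a pair consisting of a digit and a bit. Fix a nondeterministic one-tape machine $U$ that works as follows. Its tape has $D^k$ cells, numbered from $0$ and with both ends marked, and each cell initially holds a letter. Carrying a counter along the tape, $U$ finds $k$ and collects the letters in the cells $2^{-h}D^k$ for $h=1,\dots,k$. This takes $D^kk^{O(1)}$ steps. It reads an initial segment of their bits as the self-delimiting code of a nondeterministic multitape machine. It then simulates that machine on their digits, with the usual quadratic overhead in time and linear overhead in space. If the simulation accepts, $U$ enters an accepting state and stays there. The machine $U$ depends only on $D$ and has $D^{O(1)}$ states and tape symbols.

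A \emph{tile} records the content of a tape cell and, if the head is there, the state of $U$ and the transition it takes. A \emph{symbol} consists of an index, four flags, a letter, and possibly a tile. It is \emph{active} if it has a tile. The \emph{digit of a symbol} is $0$ if its index is $(0,0)$, and is the digit of its letter otherwise. There are $D^{O(1)}$ symbols. We fix $b$ so that $2^b\ge T$ and the symbols can be encoded by distinct strings of $b$ bits. Note that $b$ depends neither on $\alpha$ nor on $M$.

Let $e_1,e_2,\dots$ be the code of $M$ followed by zeros. Choose $k_0$ larger than the length of this code and so large that, for all $k\ge k_0$, the machine $U$ can accept within fewer than $D^{2k}$ steps and without leaving its tape whenever it collects the letters $(d_1,e_1),\dots,(d_k,e_k)$. This is possible by Lemma~\ref{lem:verifier}.

Assign a symbol to each non-root vertex of the skeleton, using its true index and the following rules.
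\begin{enumerate}
\item[(S1)] The flags indicate the first and last column and the first and last row of the level. They are determined by the index and by the flags of the parent, where the root is regarded as having all four.
\item[(S2)] A vertex of index $(0,0)$ whose parent is not the root has the letter of its parent.
\item[(S3)] The site $o_h$ has the letter $(d_h,e_h)$. All letters not yet specified are $(0,0)$.
\item[(S4)] A vertex is active exactly when its level is at least $k_0$. The tiles of an active level describe an accepting run of $U$ on the letters of row $0$, with the tile at $(i,t)$ describing cell $i$ at time $t$.
\end{enumerate}
By (S2), the vertex $(2^{-h}D^k,0)$ of level $k\ge h$ has the letter of $o_h$, so (S4) can be satisfied. As in~\cite{Cook}, being an accepting run is expressed by local conditions. The first row is the initial configuration, each later tile is consistent with the three nearest tiles of the preceding row, the head does not leave the tape, and a head in the last row is in the accepting state.

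Let $\Gamma$ be obtained by attaching to each non-root vertex of the skeleton the tree with the digit of its symbol. For $i\le b$, the arcs between depths $i-1$ and $i$ all point towards the skeleton or all point away from it, according to the $i$-th bit of the symbol. Deeper arcs point away. Then $\Gamma$ is a network with $G_\Gamma=G_\bd$.

\begin{lemma}\label{lem:stability}
If $K$ is sufficiently large, then every finite network $\Gamma'$ that is $K$-locally contained in $\Gamma$ is sparse and satisfies $\Phi(G_{\Gamma'})\le\alpha$.
\end{lemma}

\begin{proof}
All subgraphs that we embed into $\Gamma$ below have size bounded in terms of $D$ and $k_0$, and this determines $K$.

Call the root and the vertices incident with arcs of types $1,2,3$ the \emph{main} vertices of $\Gamma'$. Local containment shows that each has at most one parent, at most $D^3$ children, and at most one incoming and one outgoing arc of each of the types $2$ and $3$. The root has only arcs to its children. Every component of type $4$ embeds into one of the attached trees and contains at most one main vertex. No type contains a triangle. In particular, $\Gamma'$ is sparse.

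Let $q(v)\le q_0$ be the return weight of the tree at a main vertex $v$. If this tree has depth less than $b$, then $q(v)\le q_0-\xi^2$, as the walk straight to depth $b$ and back is missing. Otherwise the tree determines a symbol. That symbol is preserved by every embedding of a subgraph containing the tree and an arc of type $1$, $2$, or $3$ at $v$. If its digit is $d$, then $q(v)\le q_d$.

A main vertex $v\ne r$ is \emph{complete} if it has a parent, $D^3$ children, all four arcs of types $2$ and $3$, and a tree of depth at least $b$. We declare the root to be \emph{good} and, recursively, every complete child of a good vertex to be good. The other main vertices are \emph{bad}. The indices along the path from the root give each good vertex an \emph{address} in the skeleton. Good siblings have distinct indices, so distinct good vertices have distinct addresses.

\begin{claim}\label{clm:address}
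Two good vertices are joined by an arc of a given type and direction if and only if their addresses are.
\end{claim}

\begin{proof}
For type $1$ this holds by definition. Consider type $2$ and non-root vertices $u,v$ with parents $u',v'$. In the skeleton, $uv$ is an arc exactly when two conditions hold. First, the index of $v$ is that of $u$ plus $(1,0)$. Second, $v'=u'$ if this addition has no carry or $u'=r$, while $u'v'$ is an arc of type $2$ otherwise.

The same equivalence holds for good vertices of $\Gamma'$. To see this, embed $u,v,u',v'$ together with the parent arcs, the trees at $u$ and $v$, and the arcs of type $2$ leaving $u$ and, if $u'\ne r$, leaving $u'$. These arcs exist by completeness, and the embedding is injective. The claim follows by induction on the level of $u$. Type $3$ is treated in the same way.
\end{proof}

Since $\Gamma'$ is finite, some vertex of the skeleton is not an address. Choose such a vertex $a$ in the least possible level $k\ge1$. For $h<k$, let $d'_h$ be the digit of the good vertex with address $o_h$. Put $\bd'=(d'_1,\dots,d'_{k-1},\overline T)$.

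\begin{claim}\label{clm:accepted}
$\Phi(\bd')\le\alpha$.
\end{claim}

\begin{proof}
A good vertex of level at most $k_0$ has the same symbol as its address has in $\Gamma$. This follows by embedding its path from the root together with the attached trees. So if $k-1\le k_0$, then $\bd'\ge\bd$ termwise, and $\Phi(\bd')\le\Phi(\bd)=\alpha$.

Suppose that $k-1>k_0$. By Claim~\ref{clm:address}, the good vertices of levels below $k$ form a copy of these levels of the skeleton. The recursion for the flags, rule (S2), the rule that children of active vertices are active, and the local conditions on active tiles hold everywhere in $\Gamma$. Hence they hold in this copy. Its level $k-1$ therefore describes an accepting run of $U$. By (S2), the letters collected in this run are those at the addresses $o_1,\dots,o_{k-1}$, and their bits begin with the code of $M$. Thus $M$ accepts $(d'_1,\dots,d'_{k-1})$, and Lemma~\ref{lem:verifier} applies.
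\end{proof}

It remains to show that $G_{\Gamma'}\le G_{\bd'}$ on $\cE$. Fix $\eps$. Define $\tau(o_h)=q_0-q_{d'_h}$ for $h<k$, set $\tau(a)=\xi^6$, and let $\tau$ vanish elsewhere. By~\eqref{eq:digits},~\eqref{eq:resolvent}, and Lemma~\ref{lem:harnack},
\[
 G_{\bd'}-G_\tau\ge\rho^{2k}(0.8\xi^6-3\xi^7)>0.
\]
We prove that $G_{\Gamma'}\le G_\tau$ by applying a weighted AM--GM inequality on each arc.

For adjacent main vertices $v,u$, put $\omega_0(v,u)=\rho$ if $u$ is a child of $v$, put $\omega_0(v,u)=1/\rho$ if $u$ is its parent, and put $\omega_0(v,u)=1$ otherwise. We choose positive numbers $\omega(v,u)=1/\omega(u,v)$ as follows.

At each good vertex $v$, map the incident arcs of types $1,2,3$ injectively to the arcs at its address $\hat v$. We do so preserving types and directions, and respecting the addresses of good neighbors, as Claim~\ref{clm:address} permits. If the arc joining $v$ to $u$ is mapped to the arc joining $\hat v$ to $\hat u$, put $\omega(v,u)=f^\tau(\hat u)/f^\tau(\hat v)$. This is consistent when both ends are good. By Lemma~\ref{lem:harnack}, these numbers and their reciprocals differ from the corresponding values of $\omega_0$ by a factor of at most $1+9\xi^6$. If both ends are bad, put $\omega(v,u)=\rho(1+\xi^4)$ when $u$ is a child of $v$, and $\omega(v,u)=1$ on arcs of types $2$ and $3$.

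Writing $\eps_{vu}$ for the weight of an arc, let
\[
 L(v)=q(v)+\sum_{u\text{ main},\ u\sim v}\eps_{vu}\,\omega(v,u).
\]
We claim that $L(r)\le1-1/G_\tau$ and that $L(v)\le1$ for all other main vertices. For good vertices this follows from $(I-A^\tau)f^\tau=\mathbf 1_r$. Here we use that $q(v)\le q_0-\tau(\hat v)$ for $v\ne r$, which holds because $a$ is not an address.

If $v$ is incomplete, then it lacks a contribution of at least $\xi^2$ to the left side of~\eqref{eq:rho}. As $\omega\le(1+\xi^4)\omega_0$ everywhere, we get $L(v)\le(1-\xi^2)(1+\xi^4)<1$. If $v$ is complete and bad, then its parent is bad. Compared with~\eqref{eq:rho}, the term of the parent decreases by at least $\xi^4/4$. The other terms increase by at most $D^3\eps_1\rho\,\xi^4+9\xi^6$ in total, which is smaller. So again $L(v)<1$.

Let $A'$ be the matrix on the main vertices obtained by replacing the trees with loops. Since $2z_vz_u\le\omega(v,u)z_v^2+\omega(u,v)z_u^2$, every real vector $z$ satisfies
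\[
 z^{\mathsf T}(I-A')z\ge\sum_v\big(1-L(v)\big)z_v^2\ge z_r^2/G_\tau.
\]
For $z=(I-A')^{-1}\mathbf 1_r$, the left side equals $z_r=G_{\Gamma'}$. Hence $G_{\Gamma'}\le G_\tau\le G_{\bd'}$, and Claim~\ref{clm:accepted} completes the proof.
\end{proof}

\section{Proof of main theorem}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:tech}]
Take $j$ and $n$ from Proposition~\ref{prop:host}, the palette $H$ from Lemma~\ref{lem:expansion}, and $\Gamma$ and $K$ from Section~\ref{sec:stability}. Put $P=P(\Gamma)$, and let $\cF$ be given by Proposition~\ref{prop:family}. Then $P$ is $\cF$-deficient, and $\Lambda_P\ge\Phi(\bd)=\alpha$ by Proposition~\ref{prop:host}(ii). If $Q$ is finite and $\cF$-deficient, then Proposition~\ref{prop:family}, Proposition~\ref{prop:host}(iii), and Lemma~\ref{lem:stability} give a network $\Gamma'$ with
\[
 \Lambda_Q\le\Lambda_{P(\Gamma')}\le\max\{\alpha,\Phi(G_{\Gamma'})\}=\alpha.\qedhere
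\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The endpoints $4/27$ and $1$ are the Lagrangians of $\{(1,1,2)\}$ and $\{(1,1,1)\}$. Finite subpalettes of an $\cF$-deficient palette are $\cF$-deficient, so the first inclusion follows from Theorems~\ref{thm:KPSS},~\ref{thm:palette}, and~\ref{thm:tech}.

For the second, by Theorem~\ref{thm:LL} it suffices to show that $\piu(\cF)$ belongs to some $\cC_c$ whenever $\cF$ is finite. On input $n$, guess a palette $R$ on $m=2^{n+2}$ colors and check in time $m^{O(1)}$ whether it is $\cF$-deficient. If so, output $|R|/m^3$, which is at most $\piu(\cF)$. By Theorem~\ref{thm:palette}, some finite $\cF$-deficient $Q$ has $\Lambda_Q\ge\piu(\cF)-1/m$. Sample $m$ colors independently from an optimal weighting of $Q$ and pull the patterns back to $[m]$. The resulting palette is $\cF$-deficient, and its expected density is at least $(1-3/m)\Lambda_Q\ge\piu(\cF)-2^{-n}$. Hence some branch has a sufficiently large output.
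\end{proof}

\section{Concluding remarks}

Theorem~\ref{thm:main} falls short of an exact description of $\Pfin$, because the exponents on its two sides differ. We have not optimized the constant $1/10$, but removing it altogether would have consequences in complexity theory. Trying all guesses in the last proof shows that every member of $\Pfin$ can be approximated to within $2^{-n}$ in deterministic space $O(8^n)$. Equality in the second inclusion would therefore give this one space bound for the numbers in $\cC_c$, however large $c$ is. We know of no such simulation.

Our families are large, and the argument does not produce a single forbidden $3$-graph. It would be interesting to know whether Corollary~\ref{cor:main} holds for single $3$-graphs throughout $[4/27,1)$.

\begin{thebibliography}{99}

\bibitem{Col} G.~E. Collins, \emph{Quantifier elimination for real closed fields by cylindrical algebraic decomposition}, Lecture Notes in Comput. Sci. \textbf{33}, Springer, 1975, 134--183.

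\bibitem{Cook} S.~A. Cook, \emph{The complexity of theorem-proving procedures}, Proc. 3rd ACM Symposium on Theory of Computing, 1971, 151--158.

\bibitem{ES} P. Erd\H os and V.~T. S\'os, \emph{On Ramsey--Tur\'an type theorems for hypergraphs}, Combinatorica \textbf{2} (1982), 289--295.

\bibitem{FR} P. Frankl and V. R\"odl, \emph{Hypergraphs do not jump}, Combinatorica \textbf{4} (1984), 149--159.

\bibitem{GPRS} J. Gao, O. Pikhurko, M. Rong, and S. Sun, \emph{The spectrum of codegree Tur\'an densities of $3$-graphs}, arXiv:2611.30861.

\bibitem{KPSS} D. King, S. Piga, M. Sales, and B. Sch\"ulke, \emph{On possible uniform Tur\'an densities}, arXiv:2504.21220.

\bibitem{KKLT} D. Kr\'al', F. Ku\v cer\'ak, A. Lamaison, and G. Tardos, \emph{Uniform Tur\'an density -- palette classification}, arXiv:2505.17325.

\bibitem{Lam} A. Lamaison, \emph{Palettes determine uniform Tur\'an density}, arXiv:2408.09643.

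\bibitem{LL} H. Li and X. Liu, \emph{On possible Tur\'an densities under general uniformity conditions}, arXiv:2610.07049. Theorem numbers refer to the version titled \emph{On the structure of uniform Tur\'an densities}.

\bibitem{LLT} H. Li and X. Liu, \emph{Turing universality, computability, and incompleteness in hypergraph Tur\'an theory}, arXiv:2609.04295.

\bibitem{LLP} H. Li, X. Liu, and O. Pikhurko, \emph{Intervals of uniform Tur\'an densities}, arXiv:2608.04790.

\bibitem{LSWZ} H. Lin, G. Sun, G. Wang, and W. Zhou, \emph{Uniform Tur\'an densities of $k$-uniform hypergraphs}, arXiv:2605.15105.

\bibitem{LP} X. Liu and O. Pikhurko, \emph{Intervals of hypergraph Tur\'an densities}, arXiv:2605.25914.

\bibitem{MS} T.~S. Motzkin and E.~G. Straus, \emph{Maxima for graphs and a new proof of a theorem of Tur\'an}, Canad. J. Math. \textbf{17} (1965), 533--540.

\bibitem{Pik} O. Pikhurko, \emph{On possible Tur\'an densities}, Israel J. Math. \textbf{201} (2014), 415--454.

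\bibitem{Rei} C. Reiher, \emph{Extremal problems in uniformly dense hypergraphs}, European J. Combin. \textbf{88} (2020), 103117.

\end{thebibliography}

\appendix
\section{Denseness of palette Lagrangians}\label{app:dense}

We prove Lemma~\ref{lem:dense}. Deleting the degenerate patterns from a large blow-up changes the Lagrangian arbitrarily little. It therefore suffices to show that $[0.1227,1]\subseteq\overline{\Lpal}$. We first find a short interval and then extend it.

Throughout, $y\in[0,1]$ and $z=1-y$. Put $\mu=1/\sqrt3-1/2$ and $\theta=(\sqrt3-1)/2$, so that
\begin{equation}\label{eq:mu}
 yz^2/2+\mu y^3=\mu-z(y-\theta)^2/\sqrt3.
\end{equation}
Given a palette, add many new linearly ordered colors and all patterns $(u,u',v)$ with $u<u'$ new and $v$ old. This shows that $\overline{\Lpal}$ is closed under $g\mapsto\max_y(yz^2/2+gy^3)$. By~\eqref{eq:mu}, the iterates of $0$ converge to $\mu$.

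A finite palette $Q$ with a set $Z$ of \emph{marked} colors defines the function
\[
 \beta\longmapsto\max_{\mathbf x}\Big(\lambda_Q(\mathbf x)+\beta\sum_{v\in Z}x_v\Big)\qquad(\beta\ge0).
\]
Let $\cH$ be the set of uniform limits $h$ of such functions with $h(0)=\mu$. Its members are nondecreasing and $1$-Lipschitz, and it contains the constant function $h_0=\mu$. For $h\in\cH$, $m\ge5$, and $s\in[0,1]^m$, put
\[
 E_h(y,s)=\frac y2\Big(z^2-\sum_{i=1}^ms_i^2\Big)+y^3h\Big(\frac{s_1^2+\dots+s_5^2}{4y^2}\Big),
\]
with $E_h(0,s)=0$. Note that $E_h\le yz^2/2+\mu y^3$. Define
\begin{align*}
 (\sA_mh)(\beta)&=\max\Big\{E_h(y,s)+\beta\sum s_i:\ \sum s_i\le z\Big\},\\
 \sB_mh&=\max\Big\{E_h(y,s)+\tfrac25zy^2:\ \sum s_i=z\Big\}.
\end{align*}

We have $\sA_mh\in\cH$ and $\sB_mh\in\overline{\Lpal}$. Indeed, start with a marked palette approximating $h$. Add a long sequence of blocks of new colors, the first five of size two and the others of size one. Add all patterns $(u,u',v)$ in which $v$ is old and $u$ lies in an earlier block than $u'$. For each block $\{u,u'\}$ of size two, in one fixed order, add $(u,u',v)$ for all marked $v$. Now replace the marked set by the union of the first $m$ blocks. If the old colors have weight $y$ and the blocks have weights $s_i$, then in the limit we obtain $\sA_mh$, whose value at $0$ is $\mu$ by~\eqref{eq:mu}. For $\sB_mh$, use exactly $m$ blocks and also $\frac25$-attach the new colors to the old palette.

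Put $\beta_0=1/1280$. From now on, inequalities between functions are meant on $[0,\beta_0]$. We write $\sO_m$ for either $\sA_m$ with $m\ge5$ or $\sB_m$ with $m\ge99$.

\begin{claim}\label{clm:tame}
The maximum defining $\sO_mh$ is attained at a point with $0.3\le y\le0.65$ and $s_i\le y/40$ for all $i$. Consequently, $h\le h'+\eta$ with $\eta\ge0$ implies $\sO_mh\le\sO_mh'+\eta/3$.
\end{claim}

\begin{proof}
Up to $O(\delta^2)$, decreasing $s_i$ by $\delta$ increases $E_h$ by at least $ys_i\delta/2$, while increasing $s_i$ by $\delta$ decreases $E_h$ by at most $ys_i\delta$.

If $(\sA_mh)(\beta)=\mu$, take $y=\theta$ and $s=0$. Otherwise~\eqref{eq:mu} gives $(y-\theta)^2\le\sqrt3\beta_0$ at a maximizer. So $0.3\le y\le0.65$, and optimality gives $s_i\le2\beta_0/y\le y/40$.

For $\sB_m$, the objective is at most the concave function
\[
 v(y)=yz^2/2+\tfrac25zy^2+\mu y^3=\tfrac12y-\tfrac35y^2+(\mu+\tfrac1{10})y^3,
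\]
whose maximum is $V=0.12300\ldots$. Equal $s_i$ give $\sB_mh\ge V-2/(27m)>0.122$. Since $v(0.45)$ and $v(0.65)$ are less than $0.121$, every maximizer has $0.45\le y\le0.65$. Moving weight to the smallest coordinate of $s$ shows that $s_i\le2z/m\le y/40$.

At these points the argument of $h$ is at most $\beta_0$ and $y^3<1/3$, which gives the last assertion.
\end{proof}

\begin{claim}\label{clm:overlap}
Whenever $\sO_{m-1}$ is allowed and $m'\ge6$, we have
\[
 \sO_{m-1}\sA_6h_0\le\sO_mh_0\qquad\text{and}\qquad
 \sO_{m-1}\sA_{m'}h_0\ge\sO_{m+1}h_0-1/m'.
\]
\end{claim}

\begin{proof}
Since $\beta s_i-ys_i^2/2\le\beta^2/(2y)$, Claim~\ref{clm:tame} gives $(\sA_6h_0)(\beta)\le\mu+10\beta^2$. Take a maximizer for $\sO_{m-1}\sA_6h_0$ as in that claim, and let $\bar s$ be the largest $s_i$. Replacing $\sA_6h_0$ by $h_0$ loses at most $10y^3(5\bar s^2/(4y^2))^2\le y\bar s^2/4$. Splitting $\bar s$ into two equal coordinates then gains $y\bar s^2/4$. This proves the first inequality.

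Taking $y=\theta$ and $s_i=z/m'$ gives $(\sA_{m'}h_0)(\beta)\ge\mu+0.6\beta-1/m'$ for every $\beta\ge0$. For $h=\sA_{m'}h_0$, therefore,
\[
 E_h(y,s)\ge\frac{yz^2}2+\mu y^3-\frac y2\Big(0.7\sum_{i\le5}s_i^2+\sum_{i>5}s_i^2\Big)-\frac1{m'}.
\]
With $m-1$ coordinates of sum $S$, the minimum of the bracket is $S^2/(m-6+5/0.7)\le S^2/(m+1)$. This proves the second inequality.
\end{proof}

The proof of Claim~\ref{clm:tame} shows that $\sB_{100}h_0\le V-0.00039<0.1227$ and that $\sB_mh_0\to V>0.123$. Hence every $t\in[0.1227,0.123]$ lies in an interval $[\sB_mh_0,\sB_{m+1}h_0)$ with $m\ge100$. By Claim~\ref{clm:overlap}, it also lies in
\[
 \big[\sB_{m-1}\sA_{m'}h_0,\ \sB_{m-1}\sA_{m'+1}h_0\big)
\]
for some $m'\ge6$. We can repeat this step with the innermost operator, because the outer operators are monotone and contracting by Claim~\ref{clm:tame}. After $k$ steps, $t$ lies in an interval of length at most $3^{-k}$ whose endpoints belong to $\overline{\Lpal}$. Thus $[0.1227,0.123]\subseteq\overline{\Lpal}$.

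Finally, $j$-attaching one color shows that, for $j\in\overline{\cJ}$ and $g\in\overline{\Lpal}$ with $0<g\le j/3$, the set $\overline{\Lpal}$ contains
\[
 c_j(g)=\max_y\,(gy^3+jzy^2)=\frac{4j^3}{27(j-g)^2}.
\]
On $(0,j/3]$ this map is continuous and increasing, and its iterates converge to $j/3$. So if $[a,a']\subseteq\overline{\Lpal}$ and $c_j(a)\le a'\le j/3$, then $[a,j/3]\subseteq\overline{\Lpal}$. We apply this with $a=0.1227$ to the columns of the following table in turn.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|ccccccc}
j&3/8&2/5&1/2&3/4&1&3/2&3\\ \hline
c_j(a)<&0.1228&0.124&0.131&0.159&0.193&0.264&0.484\\
a'&0.123&1/8&2/15&1/6&1/4&1/3&1/2
\end{array}
\]
This gives $[0.1227,1]\subseteq\overline{\Lpal}$ and proves Lemma~\ref{lem:dense}.\qed

\end{document}
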